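\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\ad{\operatorname{ad}}
\def\hgt{\operatorname{ht}}
\def\diag{\operatorname{diag}}
\def\eps{\varepsilon}
\def\X{\mathcal{X}}
\def\G{\mathcal{G}}
\def\E{\mathbb{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Joint equidistribution of cusp forms in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider holomorphic newforms $f$ of fixed weight and squarefree level $q\to\infty$. Nelson proved that the mass of $f$ equidistributes after projection to $Y_0(1)$. We study its image in $Y_0(1)\times Y_0(1)$ under $z\mapsto(z,qz)$, and more generally its image in $Y_0(1)^m$ under $m$ degeneracy maps that move apart from one another. We prove unconditionally that this image equidistributes whenever the number of prime factors of $q$ tends to infinity. This establishes the modular curve version of a conjecture of Nordentoft and Toma for every newform along a density one set of squarefree levels. For arbitrary squarefree levels, primes included, we prove that every limit measure is absolutely continuous.

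The proof combines amplification, the rapid decay of Hecke correlations on a product of modular curves, a log-free large sieve, and the Atkin--Lehner symmetry of $|f|$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of results}
Fix a positive even integer $k$. Let $f$ be a holomorphic newform of weight $k$ on $\Gamma_0(q)$, with $q$ squarefree. Its \emph{mass} $\nu_f$ is the probability measure on $Y_0(q)=\Gamma_0(q)\backslash\mathbb H$ proportional to $y^{k-2}|f(z)|^2\,dx\,dy$. We write $\mu$ for the hyperbolic probability measure on any modular curve. The case $D=1$ of the following theorem was conjectured by Kowalski, Michel and VanderKam \cite{KMV} and is the main result of Nelson \cite{N}. The general case is due to Hu \cite[Theorem 1.1]{Hu}.

\begin{theorem}[Nelson, Hu]\label{thm:NH}
Fix $D$. As $q\to\infty$ through squarefree multiples of $D$, the pushforward of $\nu_f$ to $Y_0(D)$ converges weakly to $\mu$.
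\end{theorem}

Each divisor $d$ of $q$ gives a map $z\mapsto dz$ from $Y_0(q)$ to $Y_0(1)$. By Atkin--Lehner theory, Theorem \ref{thm:NH} applies to each of these maps separately. It is natural to ask whether they become \emph{independent} under $\nu_f$. Nordentoft and Toma \cite{NT} conjectured such independence for compact Shimura curves of prime level, and proved it under the generalized Riemann hypothesis. In Nelson's setting their conjecture reads as follows.

\begin{conjecture}[Joint equidistribution]\label{conj}
As $q\to\infty$, the pushforward of $\nu_f$ under $z\mapsto(z,qz)$ converges weakly to $\mu\otimes\mu$ on $Y_0(1)^2$.
\end{conjecture}

For $d,d'\mid q$ put $d*d'=dd'/(d,d')^2$. Fix $m\geq1$. For a tuple $\mathbf d=(d_1,\dots,d_m)$ of divisors of $q$, let $\mu_{f,\mathbf d}$ be the pushforward of $\nu_f$ under
\[
Y_0(q)\longrightarrow Y_0(1)^m,\qquad z\longmapsto(d_1z,\dots,d_mz).
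\]
A sequence of such tuples is \emph{separated} if $d_a*d_b\to\infty$ whenever $a\neq b$. Separation is necessary for equidistribution, since $(d_az,d_bz)$ lies on the Hecke correspondence of index $d_a*d_b$. Let $\omega(q)$ be the number of prime factors of $q$.

\begin{theorem}[Joint equidistribution for levels with many prime factors]\label{thm:main}
Let $f$ run through newforms of fixed weight and squarefree level $q$ with $\omega(q)\to\infty$, and let $\mathbf d$ run through separated $m$-tuples of divisors of $q$. Then $\mu_{f,\mathbf d}$ converges weakly to $\mu^{\otimes m}$. In particular, Conjecture \ref{conj} holds whenever $\omega(q)\to\infty$.
\end{theorem}

\begin{theorem}[Absolute continuity for all squarefree levels]\label{thm:ac}
Let $f$ run through newforms of fixed weight and squarefree level $q\to\infty$, and let $\mathbf d$ run through separated $m$-tuples of divisors of $q$. Then the measures $\mu_{f,\mathbf d}$ are tight, and each of their weak limits is absolutely continuous with respect to $\mu^{\otimes m}$.
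\end{theorem}

\begin{remark}
In Theorem \ref{thm:main}, $\omega(q)$ may grow arbitrarily slowly, the prime factors may have any sizes, and no newform is excluded. Thus for each bounded continuous $\phi$ on $Y_0(1)^2$ and each $\delta>0$ there is an $r$ such that
\[
|\mu_{f,(1,q)}(\phi)-\mu^{\otimes2}(\phi)|\leq\delta
\]
for every newform $f$ of weight $k$ and squarefree level $q$ with $\omega(q)>r$. Only $O_r(x(\log\log x)^{r-1}/\log x)$ squarefree levels $q\leq x$ fail the last condition.
\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} when $\omega(q)$ stays bounded, for instance when $q$ is prime. In that case Theorems \ref{thm:NH} and \ref{thm:ac} show that each limit has a density with uniform marginals, but we have not shown that the density is constant. We also give no rate of convergence.
\end{remark}

\subsection{A brief review of earlier work}
Nelson's proof adapts the method of Holowinsky and Soundararajan \cite{HS}, which combines a sieve bound for shifted convolution sums with weak subconvexity for a triple product $L$-function. His theorem was extended to all levels by Nelson, Pitale and Saha \cite{NPS}. Wattanawanichkul \cite{W} gave an effective form, and Guo and Peng \cite{GP} obtained locally uniform convergence of the densities. These results concern one projection at a time.

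With two projections, the integral of $\phi_1(z)\phi_2(qz)$ against $\nu_f$ is no longer governed by a single $L$-value. Nordentoft and Toma expand it spectrally and bound a fractional moment of triple product $L$-functions under the Riemann hypothesis. Their approach parallels that of Blomer, Brumley and Khayutin \cite{BBK} to the mixing conjecture of Michel and Venkatesh. We use no central $L$-values beyond those implicit in Theorem \ref{thm:NH}, which is an input to our proof.

\subsection{What is needed for several projections}
The argument has four parts.

\begin{enumerate}
\item The measure $\nu_f$ is invariant under the Atkin--Lehner involutions. When there are many of them, the average of a test function of mean zero over its translates is small outside a set of small measure. A failure of equidistribution therefore makes $\nu_f$ concentrate on a small subset of a product of modular curves. Playing symmetry against non-concentration in this way goes back to Linnik; see \cite{EMV}.

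\item Hecke operators show that a set carrying much of the mass must often return to itself. This is the principle used by Rudnick--Sarnak \cite{RS} and Bourgain--Lindenstrauss \cite{BL}, and we implement it with an amplifier in the manner of Iwaniec--Sarnak \cite{IS}. At Hecke distance $n$, the required frequency of return is about $n^{-1/2}$. On one curve this is consistent even with the Ramanujan conjecture. On a \emph{product}, a set with small sections returns with frequency $O(n^{-3/4})$, because two factors mix at once. So the mass must lie on a much smaller set. We iterate this, keeping the complexity of the sets under control.

\item To keep the sections small we need a non-concentration estimate on a single curve $Y_0(D)$, $D\mid q$, for sets of measure $D^{-o(1)}$ (Proposition \ref{prop:single}). Concentration would give a nonnegative function $u$ such that $u^{1-it}$, for many $t$, correlates with Maass forms whose eigenvalues correlate with $p^{it/2}$. A log-free large sieve rules this out.

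\item The level may be divisible by all the primes that we would like to use in the amplifier. At such scales Atkin--Lehner operators take the place of Hecke operators.
\end{enumerate}

\subsection{Plan for the paper}
Section \ref{sec:background} collects background. Section \ref{sec:single} proves the estimate on a single curve. Section \ref{sec:main} carries out the iteration, using from \S\ref{sec:single} only the statement of Proposition \ref{prop:single}. Both theorems are deduced in \S\ref{sec:proofs} from Proposition \ref{prop:limit}.

\subsection{Notation and conventions}
The level $q$ is always squarefree. Implied constants may depend on $k$. Norms and inner products are taken in $L^2$ of the relevant uniform probability measure, and we write $\mu(w)=\int w\,d\mu$ also on products. We put $\hgt(z)=\max_{\gamma\in\SL_2(\mathbb Z)}\Im\gamma z$, so that $\mu\{\hgt>Y\}\leq1/Y$.

\section{Background on automorphic forms}\label{sec:background}

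\subsection{The tower of modular curves}
Set
\[
\G=\{g\in\GL_2(\mathbb A_{\mathrm{fin}}):\det g\in\mathbb Q_{>0}\},\qquad
\X=\GL_2^+(\mathbb Q)\backslash(\mathbb H\times\G).
\]
Let $K(M)\subset K_0(M)\subset K=\SL_2(\widehat{\mathbb Z})$ be the usual congruence subgroups. By strong approximation, $\X/K(M)=\Gamma(M)\backslash\mathbb H$. The space $\X$ carries a probability measure $\mu$ invariant under the right translations $R(g)$, $g\in\G$. Rational scalars act trivially.

A function on a finite power $\X^I$ has \emph{level} $M$ if it is $K(M)$-invariant in each variable. It is \emph{$\Lambda$-Lipschitz} if it is so in each $\mathbb H$-variable separately, for the hyperbolic metric. It has \emph{complexity at most $R$} if it takes values in $[0,1]$, has some level $M\leq R$, and is $R$-Lipschitz.

The \emph{degree} of $g\in\G$ is the positive integer $n$ with $g\in\mathbb Q^\times K\diag(n,1)K$. We have $\deg g^{-1}=\deg g$. Translation by $g$ preserves Lipschitz constants and takes level $M$ to level $M\deg g$.

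For $d\mid q$ let $W_d\in\GL_2^+(\mathbb Q)$ be an Atkin--Lehner matrix of determinant $d$ for $\Gamma_0(q)$. Let $\mathcal W$ be the group generated by these and $\mathbb Q^\times\Gamma_0(q)$. The degree identifies $\mathcal W/\mathbb Q^\times\Gamma_0(q)$ with the abelian group of divisors of $q$ under $*$. The coset $W_dK=\diag(1,d)K$ does not depend on $q$, and $R(W_d)\phi(z)=\phi(dz)$ for $\phi$ of level one.

The Kim--Sarnak exponent $7/64$ \cite{KS} shows that the primitive Hecke average of degree $n$, with $n$ prime to the level, has norm $O_\eps(n^{-1/2+7/64+\eps})$ on functions of mean zero on any congruence quotient. Consequently, if $u,v\in L^2(\X)$ have level $M$, and $n$ is the largest divisor of $\deg g$ prime to $M$, then
\begin{equation}\label{eq:mix}
\bigl|\langle R(g)u,v\rangle-\mu(u)\overline{\mu(v)}\bigr|\ll n^{-3/8}\|u\|\,\|v\|,
\end{equation}
with an absolute constant. (The remaining factor of $g$ is absorbed into $u$, whose level stays prime to $n$.)

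For $w$ on $\X^I$, let $E_iw$ be the function on $\X$ obtained by integrating out all variables except the $i$th.

\begin{lemma}\label{lem:tensor}
Let $w\in L^2(\X^I)$ be real and of level $M$. Let $\mathbf g=(g_i)\in\G^I$, where every $g_i$ has the same degree $n$, prime to $M$. With an absolute constant $C$,
\begin{align}
|\langle R(\mathbf g)w,w\rangle|&\leq Cn^{-3/8}\|w\|^2+\mu(w)^2,\label{eq:one}\\
|\langle R(\mathbf g)w,w\rangle|&\leq Cn^{-3/4}\|w\|^2+\sum_{i\in I}\|E_iw\|^2.\label{eq:two}
\end{align}
\end{lemma}

\begin{proof}
The compression of $R(g_i)$ to functions of level $M$ is a contraction. It fixes the constants, and acts on their orthogonal complement with norm $O(n^{-3/8})$. Decompose $w=\sum_{S\subset I}w_S$ orthogonally, with $w_S$ of mean zero in each variable in $S$ and constant in the others. The tensor product of the compressions respects this decomposition. Its norm is $O(n^{-3/8})$ on the components with $|S|\geq1$, and $O(n^{-3/4})$ on those with $|S|\geq2$. Finally, $w_\emptyset=\mu(w)$ and $E_iw=w_\emptyset+w_{\{i\}}$.
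\end{proof}

\subsection{Holomorphic newforms}
Let $F$ be the multiple of $y^{k/2}|f|$ with $d\nu_f=F^2d\mu$, regarded as a function on $\X$. It is bounded, and is invariant under $K_0(q)$ and $\mathcal W$. Since $\Delta\log F=-k/2$ away from the zeros of $f$, we have $\Delta F^2=4|\nabla F|^2-kF^2$. Hence
\begin{equation}\label{eq:grad}
\|\nabla F\|^2=k/4.
\end{equation}
We normalize the Hecke operators $T_n$ and eigenvalues $\lambda_f(n)$ so that Deligne's bound reads $|\lambda_f(p)|\leq2$.

\begin{lemma}\label{lem:cusp}
We have $\int\hgt^{1/2}d\nu_f\ll1$, uniformly in $q$.
\end{lemma}

\begin{proof}
We may assume $q\geq3$. Put $\sigma=1+1/\log q$ and $\psi(q)=\sum_{d\mid q}d$. For $1\leq s\leq\sigma$ we have
\[
\frac{L'}{L}(s,\ad f)=\sum_\varrho\Re\frac1{s-\varrho}+O(\log q),
\]
summed over the nontrivial zeros. No zero has $\Re\varrho>1-c/\log q$ and $|\Im\varrho|\leq1$ \cite[Theorem 5.44]{IK}, so each term is at most a constant times its value at $s=\sigma$. At that point $L'/L\ll\log q$ by Deligne's bound. Thus $L(\sigma,\ad f)\ll L(1,\ad f)$, and
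\[
\mathcal D:=\sum_n\frac{\lambda_f(n)^2}{n^\sigma}
=\frac{\zeta(\sigma)L(\sigma,\ad f)}{\zeta(2\sigma)\prod_{p\mid q}(1+p^{-\sigma})}
\ll\frac{q\log q}{\psi(q)}L(1,\ad f).
\]
By Deligne's bound and \cite[Theorem 01]{HT}, for $x\geq1$,
\[
\sum_{n\leq x}\lambda_f(n)^2\ll\frac{x}{\log2x}\sum_{n\leq x}\frac{\lambda_f(n)^2}{n}\leq\frac{x^\sigma\mathcal D}{\log2x}.
\]
There is one cusp of each width $d\mid q$, and an Atkin--Lehner operator carries it to $\infty$. The squared Petersson norm of the normalized newform is $\asymp qL(1,\ad f)$; see \cite[\S2.1]{N}. So for $Y\geq1$, Parseval's identity gives
\[
\nu_f\{\hgt>Y\}\ll\frac{1}{qL(1,\ad f)}\sum_{d\mid q}\sum_n\lambda_f(n)^2e^{-nY/d}
\ll\frac1Y\sum_{d\mid q}\frac{d}{\psi(q)}\,\frac{\log q}{\log(2+d/Y)}.
\]
In the last sum the divisors $d<q^{1/2}$ contribute $O(1)$, and the others $O(\log2Y)$. The lemma follows by integrating in $Y$.
\end{proof}

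\subsection{Maass forms}\label{sec:maass}
Let $D\leq Q$ be squarefree. Let $\mathcal F_2$ be the set of cuspidal representations generated by Maass newforms of trivial character, level dividing $D$, and spectral parameter at most $Q^{10}$ in absolute value. Let $\mathcal F_3$ be the set of their adjoint lifts \cite{GJ}. A nontrivial quadratic twist of a member of $\mathcal F_2$ never has squarefree conductor. Hence the lifts are cuspidal, and by \cite[Theorem 4.1.2]{R} distinct members have distinct lifts.

Let $\mathcal F$ be either family. It has $Q^{O(1)}$ members, each self-dual, with real coefficients $\lambda_\pi(n)$ and local parameters at most $p^{7/32}$ in absolute value \cite{KS}. We use the following facts from Rankin--Selberg theory, for which see \cite[\S2]{ST}. For $\pi,\pi'\in\mathcal F$, the function $L(s,\pi\times\pi')$ is holomorphic for $\Re s>1/2$, except for a simple pole at $s=1$ when $\pi=\pi'$. Away from the pole it is $O((Q|s|)^{O(1)})$ there. Moreover
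\begin{equation}\label{eq:RS}
\sum_{p\nmid D}\frac{\lambda_\pi(p)^2\log p}{p^{1+1/\log Q}}\ll\log Q.
\end{equation}

Let $\mathcal H\subset L^2(Y_0(D))$ be the subspace fixed by all Atkin--Lehner involutions of level $D$. These involutions permute the standard basis of each old class transitively up to sign. So each cuspidal representation contributes at most one dimension to $\mathcal H$.

\subsection{Eisenstein series}
The continuous spectrum of $Y_0(D)$ is spanned by the series $E(dz,\frac12+it)$, $d\mid D$. Their normalized Gram matrix is the tensor product over $p\mid D$ of the matrices $\left(\begin{smallmatrix}1&c_p\\c_p&1\end{smallmatrix}\right)$, where $c_p=2\sqrt p\cos(t\log p)/(p+1)$. Its least eigenvalue is at least $18^{-\omega(D)}$. Also $E(z,\frac12+it)\ll(1+|t|)^{O(1)}\hgt(z)^{1/2}$. Therefore, for $v\in\mathcal H$ and $T\geq1$, the projection of $v$ to the constants and the continuous spectrum with $|t|\leq T$ has norm
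\begin{equation}\label{eq:eis}
\ll6^{\omega(D)}T^{O(1)}\int|v|\hgt^{1/2}d\mu.
\end{equation}

\section{Estimates on a single modular curve}\label{sec:single}

In this section $Q$ is sufficiently large in terms of $k$, and
\begin{equation}\label{eq:range}
\ell=\log\log Q,\qquad D\mid q,\quad D\leq Q,\qquad L=Q^\eta,\quad\ell^{-1/3}\leq\eta\leq1.
\end{equation}
No upper bound on $q$ is assumed.

\begin{proposition}\label{prop:single}
There is an absolute constant $C_0$ with the following property. Assume \eqref{eq:range}, and suppose that at most $L^{1/2}$ primes in $(L,L^2]$ divide $q$. Then every measurable $\phi:Y_0(D)\to[0,1]$ with $\mu(\phi)\leq L^{-3C_0}$ satisfies $\nu_f(\phi)\leq3\ell^{-2}$.
\end{proposition}

We keep these hypotheses throughout the section. Let $\mathcal P$ be the set of primes in $(L,L^2]$ not dividing $q$. Then $\frac12\leq\sum_{p\in\mathcal P}1/p\leq1$. We write $\E_p$ for the average over $\mathcal P$ with weights proportional to $1/p$.

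\subsection{A log-free large sieve}
The next lemma follows the method of Duke--Kowalski \cite{DK}, with Selberg weights as in Brumley--Thorner--Zaman \cite{BTZ} and Thorner--Zaman \cite{TZ}. We give the proof because we sift only up to a small power of the conductor.

\begin{lemma}\label{lem:sieve}
There is an absolute constant $C_1$ such that the following holds for $x\geq Q^{C_1}$ and $\mathcal F\in\{\mathcal F_2,\mathcal F_3\}$. If $c_n$ is supported on squarefree $n\in(x,ex]$ that are prime to $D$ and have no prime factor $\leq L$, then
\[
\sum_{\pi\in\mathcal F}\Bigl|\sum_nc_n\lambda_\pi(n)\Bigr|^2\leq e^{O(1/\eta)}\frac{x}{\log Q}\sum_n|c_n|^2.
\]
\end{lemma}

\begin{proof}
Let $\sum^\flat$ denote a sum over squarefree integers prime to $D$. Fix a smooth $V\geq1_{[1,e]}$ supported in $[\frac12,3]$. For squarefree $d$ prime to $D$,
\[
\sideset{}{^\flat}\sum_{n\equiv0\,(d)}\frac{\lambda_\pi(n)\lambda_{\pi'}(n)}{n^s}=L(s,\pi\times\pi')G_d(s).
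\]
At $p\nmid dD$ the Euler factor of $G_d$ is $1+O(p^{7/8-2\Re s})$. So $G_d$ is holomorphic and $O((dQ)^{O(1)})$ for $\Re s\geq31/32$. A contour shift gives
\begin{equation}\label{eq:asymp}
\sideset{}{^\flat}\sum_{n\equiv0\,(d)}\lambda_\pi(n)\lambda_{\pi'}(n)V(n/x)
=1_{\pi=\pi'}\,r_\pi\gamma_\pi(d)x+O\bigl(x^{31/32}(dQ)^{O(1)}\bigr),
\end{equation}
where $r_\pi\geq0$ and $\gamma_\pi(d)=\prod_{p\mid d}\lambda_\pi(p)^2/(p+\lambda_\pi(p)^2)$.

Let $U$ be a large fixed power of $Q$. Divide \eqref{eq:asymp}, with $d=1$ and $\pi'=\pi$, by $x$, and integrate against $dx/x$ over $[U^{1/2},U/3]$. Since the sum below is at least $1$, the error term can be absorbed, and we obtain
\[
\sideset{}{^\flat}\sum_{d\leq U}\frac{\lambda_\pi(d)^2}{d}\gg r_\pi\log Q.
\]
Let $S_\pi$ be the part of this sum in which all prime factors of $d$ are at most $L$. By \eqref{eq:RS}, the product of $1+\lambda_\pi(p)^2/p$ over $L<p\leq U$, $p\nmid D$, is $e^{O(1/\eta)}$. Hence
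\[
r_\pi/S_\pi\leq e^{O(1/\eta)}/\log Q.
\]
Selberg's sieve provides real weights $\xi_\pi(d)$, supported on the integers occurring in $S_\pi$, with $\xi_\pi(1)=1$, $|\xi_\pi(d)|\leq1$, and
$\sum_{d,d'}\xi_\pi(d)\xi_\pi(d')\gamma_\pi([d,d'])=1/S_\pi$.

By duality it suffices to bound $\sum_n|\sum_\pi b_\pi\lambda_\pi(n)|^2$, summed over the $n$ allowed in the lemma. By \eqref{eq:asymp} this is at most
\begin{multline*}
\sideset{}{^\flat}\sum_nV(n/x)\Bigl|\sum_\pi b_\pi\lambda_\pi(n)\sum_{d\mid n}\xi_\pi(d)\Bigr|^2\\
\leq\Bigl(x\max_\pi\frac{r_\pi}{S_\pi}+x^{31/32}Q^{O(1)}\Bigr)\sum_\pi|b_\pi|^2.
\end{multline*}
Taking $C_1$ large completes the proof.
\end{proof}

\begin{corollary}\label{cor:few}
Let $|b_p|\leq1$ and $P_\pi(t)=\sum_{p\in\mathcal P}b_p\lambda_\pi(p)p^{-1+it}$. With an absolute $c>0$,
\begin{align}
\#\{\pi\in\mathcal F:|P_\pi(0)|\geq\ell^{-11}\}&\leq\exp\bigl(O(\ell^{1/3}\log\ell)\bigr),\label{eq:few}\\
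\int_{-1}^1\max_{\pi\in\mathcal F}|P_\pi(t)|\,dt&\ll\exp(-c\ell^{2/3}).\label{eq:rare}
\end{align}
\end{corollary}

\begin{proof}
We use Linnik's device of raising to a power. Put $a=\lceil C_1\ell^{1/3}\rceil$, and let $P_\pi^*(t)$ be the contribution to $P_\pi(t)^a$ of tuples of distinct primes. By \eqref{eq:RS} and the bound on the local parameters,
\[
\sum_{p\in\mathcal P}\frac{|\lambda_\pi(p)|}{p}\ll a,\qquad\sum_{p\in\mathcal P}\frac{\lambda_\pi(p)^2}{p^2}\ll L^{-1/2}.
\]
Therefore $|P_\pi^a-P_\pi^*|\leq e^{O(a\log a)}L^{-1/2}\leq1/\log Q$.

Now $P_\pi^*(t)=\sum c_n\lambda_\pi(n)n^{-1+it}$, where $Q^{C_1}<n\leq Q^{2a}$ and $\sum|c_n|^2/n\leq a!^2$. Split this sum into $O(a\log Q)$ intervals $(x,ex]$. Cauchy--Schwarz and Lemma \ref{lem:sieve} give
\[
\sum_\pi|P_\pi^*(0)|^2\leq e^{O(a\log a)}.
\]
Since $\ell^{-11a}\geq2/\log Q$, this proves \eqref{eq:few}.

Gallagher's inequality \cite{G} states that
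$\int_{-1}^1|\sum z_nn^{it}|^2dt\ll\int_0^\infty|\sum_{x<n\leq ex}z_n|^2\,dx/x$.
With Lemma \ref{lem:sieve} it yields
\[
\sum_\pi\int_{-1}^1|P_\pi^*(t)|^2\,dt\leq e^{O(a\log a)}/\log Q.
\]
By H\"older's inequality, the left side of \eqref{eq:rare} is $\ll a^{O(1)}e^{-\ell/(2a)}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:single}}
Let $\rho$ be the density, with respect to $\mu$, of the pushforward of $\nu_f$ to $Y_0(D)$. It is the average of $F^2$ over the fibres. Put
\[
h=\max(\rho^{1/2}-L^{C_0},0)\in\mathcal H.
\]
Then $\nu_f(\phi)\leq2L^{2C_0}\mu(\phi)+2\|h\|^2$, so it suffices to show that $\|h\|^2\leq\ell^{-2}$. Suppose this fails.

\emph{Step 1: a nonnegative function of large norm.}
Set
\[
\mathcal T=\E_p(T_p+T_{p^2}),\qquad u=\mathcal Th\geq0.
\]
For $n$ prime to $q$ we have $|\lambda_f(n)|F\leq T_nF$. An isogeny of degree $n$ matches the fibres of $Y_0(q)\to Y_0(D)$ bijectively, so Minkowski's inequality gives $|\lambda_f(n)|\rho^{1/2}\leq T_n\rho^{1/2}$. The relation $\lambda_f(p^2)=\lambda_f(p)^2-1$ implies $|\lambda_f(p)|+|\lambda_f(p^2)|\geq1$. Thus $\mathcal T\rho^{1/2}\geq\rho^{1/2}$, and
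\begin{equation}\label{eq:ulow}
\|u\|\geq\langle h,\mathcal T\rho^{1/2}\rangle\geq\|h\|^2>\ell^{-2}.
\end{equation}

\emph{Step 2: reduction to cusp forms.}
Let $\Pi$ be the projection of $\mathcal H$ to the cusp forms of spectral parameter at most $L^{10}$ in absolute value. We claim that, if $C_0$ is large enough,
\begin{equation}\label{eq:cuspidal}
\|v-\Pi v\|\ll L^{-8}\qquad\text{for }v=h\text{ and for }v=u^{1-it},\ |t|\leq1.
\end{equation}
The set $\Omega=\{h>0\}$ has measure at most $L^{-2C_0}$, so $\int_\Omega\hgt^{1/2}d\mu\ll L^{-C_0}$. Cauchy--Schwarz and Lemma \ref{lem:cusp} give $\int h\hgt^{1/2}d\mu\ll L^{-C_0/2}$. By \eqref{eq:grad}, $\|\nabla h\|\ll1$. We also have the trivial bounds
\[
\|T_p\|\ll L,\quad\|\mathcal T\|\ll L^2,\quad\mathcal T\hgt^{1/2}\ll L^4\hgt^{1/2},\quad|\nabla u|\leq\mathcal T|\nabla h|.
\]
So each $v$ in \eqref{eq:cuspidal} has $\|\nabla v\|\ll L^2$ and $\int|v|\hgt^{1/2}d\mu\ll L^{4-C_0/2}$. The first bound disposes of the spectrum above $L^{10}$. The second disposes of the rest by \eqref{eq:eis}, because $6^{\omega(D)}\leq\exp(O(\ell^{-1}\log Q))\leq L$.

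\emph{Step 3: a majorant.}
Take an orthonormal Hecke--Laplace eigenbasis of $\Pi\mathcal H$. Let $\mathcal E$ consist of those of its members whose $\mathcal T$-eigenvalue exceeds $\ell^{-10}$ in absolute value. Apply \eqref{eq:few} to both $\mathcal F_2$ and $\mathcal F_3$. By the multiplicity statements in \S\ref{sec:maass},
\begin{equation}\label{eq:Esize}
|\mathcal E|\leq\exp\bigl(O(\ell^{1/3}\log\ell)\bigr).
\end{equation}
Put $H=(\sum_{g\in\mathcal E}|g|^2)^{1/2}$. Then $\|H\|^2=|\mathcal E|$, and every $v$ in the span of $\mathcal E$ satisfies $|v|\leq\|v\|H$ pointwise. This span is stable under each $T_p$.

Write $u=u_1+u_2$, where $u_1$ is the projection of $u$ to that span. By \eqref{eq:RS}, every $v\in\Pi\mathcal H$ satisfies $\E_p\|T_pv\|^2\ll\ell^{1/3}\|v\|^2$ and $\|\mathcal Tv\|\ll\ell^{1/3}\|v\|$. Using $\|h\|\leq1$ and \eqref{eq:cuspidal} for $h$, we get
\begin{equation}\label{eq:norms}
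\|u\|\ll\ell^{1/3},\qquad\E_p\|T_pu_1\|^2\ll\ell,\qquad\E_p\|T_pu_2\|^2\ll\ell^{-19}.
\end{equation}

\emph{Step 4: comparison along a random Hecke edge.}
Choose $p$ according to $\E_p$. Independently choose $x\in Y_0(D)$ with density $u^2/\|u\|^2$. Then choose $x'$ uniformly among the $p+1$ Hecke neighbours of $x$. Consider the random variable
\[
Z=p^{1/2}H(x')/u(x).
\]
By \eqref{eq:ulow} and \eqref{eq:norms},
\begin{equation}\label{eq:Zmean}
\E Z\leq\|u\|^{-2}\E_p\langle T_pu,H\rangle\ll\ell^5|\mathcal E|^{1/2}.
\end{equation}
Given $p$, the density of $x'$ is the average of $u^2/\|u\|^2$ over the neighbours of $x'$. Since $u\geq0$, this is at most $(T_pu)^2/\|u\|^2$. Hence the event $|T_pu_2(x')|>\frac12T_pu(x')$ has probability at most
\[
4\|u\|^{-2}\E_p\|T_pu_2\|^2\ll\ell^{-15}.
\]
The event $\|T_pu_1\|>\ell$ has probability $O(1/\ell)$. Outside these two events,
\[
p^{-1/2}u(x)\leq T_pu(x')\leq2|T_pu_1(x')|\leq2\ell H(x').
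\]
Combining this with \eqref{eq:Esize}, \eqref{eq:Zmean} and Markov's inequality, we find that with probability at least $\frac12$,
\begin{equation}\label{eq:Z}
Z\geq(2\ell)^{-1}\quad\text{and}\quad|\log Z|\leq\ell^{1/2}.
\end{equation}

\emph{Step 5: twisting.}
Let $\varphi$ be the triangular probability density on $[-\ell^{-1/2},\ell^{-1/2}]$. Its Fourier transform is nonnegative, and is at least $\frac12$ on $[-\ell^{1/2},\ell^{1/2}]$. By \eqref{eq:Z},
\[
\int\varphi(t)\,\E Z^{1+it}\,dt\geq(8\ell)^{-1}.
\]
On the other hand,
\[
\E Z^{1+it}=\|u\|^{-2}\int\bigl(A_tu^{1-it}\bigr)H^{1+it}\,d\mu,\qquad
A_t=\E_p\,\frac{p^{1+it/2}}{p+1}\,T_p.
\]
By \eqref{eq:cuspidal},
\[
\|A_tu^{1-it}\|\ll\|u\|\max_{\pi\in\mathcal F_2}|P_\pi(t/2)|+L^{-7},
\]
where $P_\pi$ is formed with $b_p=p/(p+1)$. Now \eqref{eq:rare} gives
\[
\ell^{-1}\ll\ell^{5}|\mathcal E|^{1/2}\exp(-c\ell^{2/3}).
\]
For large $Q$ this contradicts \eqref{eq:Esize}. \qed

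\section{Main estimates}\label{sec:main}

Given a finite tuple $(\gamma_i)_{i\in I}$ of elements of $\mathcal W$, define
\[
\iota:\X\to\X^I,\quad x\mapsto(x\gamma_i)_{i\in I},\qquad\nu(w)=\int(w\circ\iota)\,F^2\,d\mu.
\]
Each one-variable marginal of $\nu$ is $\nu_f$. We use the scales
\[
\eps_j=\exp(-e^{j^{7/8}}),\qquad R_j=\eps_j^{-j^{1/8}},\qquad
N_j=\Bigl\lfloor\frac{j^{1/8}}{200}\Bigr\rfloor,\qquad L_j=\eps_j^{-1/(40N_j)}.
\]
The index $j$ is always taken sufficiently large. Then
\begin{equation}\label{eq:scales}
\eps_j^{1+j^{-1/8}}\leq\eps_{j+1}\leq\tfrac12\eps_j,\qquad
R_j^2/\eps_j\leq R_{j+1}^2,\qquad R_{j+2}\leq R_j^2.
\end{equation}

\subsection{Passage to a smaller set}

\begin{lemma}\label{lem:step}
Write $\eps=\eps_j$, $N=N_j$, $L=L_j$, and suppose $|I|\leq\eps^{-1/10}$. Let $w:\X^I\to[0,1]$ be $\Lambda$-Lipschitz of level $M$, with $\mu(w)\leq\eps$ and $\omega(M)\leq(\log\eps)^2$. Then there are $(\Lambda/\eps)$-Lipschitz functions $w':\X^I\to[0,1]$ and $u_i:\X\to[0,1]$, $i\in I$, such that
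\begin{equation}\label{eq:step}
\nu(w)\leq\nu(w')+2(0.9)^N+\sum_{i\in I}\nu_f(u_i),
\end{equation}
and:
\begin{enumerate}
\item $\mu(w')\leq\eps_{j+1}$, and $w'$ has a level $M'\leq M/\eps$ with $\omega(M')\leq\omega(M)+N$;
\item each $u_i$ has level $M$, and $\mu(u_i)\leq\eps^{1/2}$;
\item all $u_i$ vanish if more than $L^{1/2}$ primes in $(L,L^2]$ divide $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta=(0.9)^N$. We first construct a positive measure $\alpha$ on $\G$ with $F\leq R(\alpha)F$. Let $\check\alpha$ be its image under inversion, and write $\alpha*\check\alpha=\sum_n\beta_n$, where $\beta_n$ is supported in degree $n$. Each $\beta_n$ is invariant under inversion.

\emph{Case A: more than $L^{1/2}$ primes in $(L,L^2]$ divide $q$.}
Let $P$ be a product of $N$ of them that do not divide $M$. This is possible since $N+\omega(M)\leq L^{1/2}$. Let $\alpha$ be the uniform probability measure on $\{W_e:e\mid P\}$. Then $R(\alpha)F=F$. The $\beta_n$ have total mass $1$, and $\beta_1$ has mass $2^{-N}$. Put $u_i=0$.

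\emph{Case B: otherwise.}
Let $P$ be a product of $N$ primes in $(L,L^2]$ not dividing $qM$. For $p\mid P$ and even $e\geq0$, let $\sigma_{p,e}$ be the $\SL_2(\mathbb Z_p)$-bi-invariant probability measure on the elements of $\SL_2(\mathbb Q_p)$ of degree $p^e$. For $e\geq2$ and $\psi=p^e+p^{e-1}$, the triangle inequality in the Hecke eigenvalue equation gives
\[
\psi^{1/2}R(\sigma_{p,e})F\geq sF,\qquad s=\frac{|\lambda_f(p^e)-\lambda_f(p^{e-2})/p|}{(1+1/p)^{1/2}}.
\]
Since $\lambda_f(p^4)=\lambda_f(p^2)^2-\lambda_f(p^2)-1$, one of $|\lambda_f(p^2)|$ and $|\lambda_f(p^4)|$ is at least $2/5$. So we may choose $e\in\{2,4\}$ with $s\geq1/3$. Set
\[
\alpha_p=\frac{\sigma_{p,0}+s\psi^{1/2}\sigma_{p,e}}{1+s^2},
\]
so that $R(\alpha_p)F\geq F$. Counting backtracking paths in the tree shows that $\sigma_{p,e}*\sigma_{p,e}$ has mass $1/\psi$ in degree $1$, and mass at most $p^{i-e}$ in degree $p^{2i}$. Hence $\alpha_p*\alpha_p$ has mass $(1+s^2)^{-1}\leq0.9$ in degree $1$, and mass at most $2p^i$ in degree $p^{2i}$ for $1\leq i\leq4$. Let $\alpha$ be the convolution of the $\alpha_p$. Put
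\[
u_i=\min(1,\eps^{-1/2}E_iw).
\]

In both cases (2) and (3) hold. At most $5^N$ degrees $n$ occur, all dividing $P^8$, and
\begin{equation}\label{eq:beta}
\|\beta_1\|\leq\delta,\qquad\|\beta_n\|\leq2^Nn^{1/2},\qquad L<n\leq P^8\leq\eps^{-2/5}\quad(n\neq1).
\end{equation}
We have $\iota(xg)=\iota(x)g^\iota$, where $g^\iota=(\gamma_i^{-1}g\gamma_i)_i$. If $g$ lies in the support of $\beta_n$, every entry of $g^\iota$ has degree $n$. In Case A this holds because $\mathcal W/\mathbb Q^\times\Gamma_0(q)$ is abelian. In Case B it holds because $\gamma_i\in\mathbb Q^\times\GL_2(\mathbb Z_p)$ for $p\mid P$.

Define functions on $\X^I$ by
\begin{gather*}
w_1=w\prod_i\bigl(1-u_i(x_i)\bigr),\qquad\Theta=\sum_{n>1}\int R(g^\iota)w_1\,d\beta_n(g),\\
w'=w_1\min(1,\Theta/\delta),\qquad b=w_1-w'.
\end{gather*}
Then $w\leq w'+b+\sum_iu_i(x_i)$, and $\Theta\leq\delta$ wherever $b>0$.

We first bound $\nu(b)$. Write $b$ also for $b\circ\iota$. Since $F\leq R(\alpha)F$ and $\|F\|=1$,
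\[
\nu(b)^2\leq\langle bF,R(\alpha)F\rangle^2\leq\|R(\check\alpha)(bF)\|^2=\sum_n\langle R(\beta_n)(bF),bF\rangle.
\]
The term $n=1$ is at most $\delta\nu(b)$. In the other terms use $2F(x)F(xg)\leq F(x)^2+F(xg)^2$, the symmetry of $\beta_n$, and $b\leq w_1$. Their sum is then at most $\nu(b\Theta)\leq\delta\nu(b)$. Thus $\nu(b)\leq2\delta$, which proves \eqref{eq:step}.

Next, $\mu(w')\leq\delta^{-1}\langle\Theta,w_1\rangle$. In Case A, \eqref{eq:one} gives
\[
\langle\Theta,w_1\rangle\ll L^{-3/8}\eps+\eps^2.
\]
In Case B we have $E_iw_1\leq(1-u_i)E_iw\leq\eps^{1/2}$, so that $\|E_iw_1\|^2\leq\eps^{3/2}$. Then \eqref{eq:two} and \eqref{eq:beta} give
\[
\langle\Theta,w_1\rangle\ll\sum_{n>1}2^Nn^{1/2}\bigl(n^{-3/4}\eps+|I|\eps^{3/2}\bigr)\leq10^N\bigl(L^{-1/4}+\eps^{1/5}\bigr)\eps,
\]
where the sum is over the degrees that occur. In either case $\mu(w')\ll12^NL^{-1/4}\eps$. For large $j$ it follows that
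\[
\mu(w')\leq L^{-1/5}\eps=\eps^{1+1/(200N)}\leq\eps_{j+1}.
\]

Finally, $w'$ has level $MP^8$. The functions $u_i$ and $w_1$ are $2\Lambda\eps^{-1/2}$-Lipschitz. By \eqref{eq:beta}, the Lipschitz constant of $w'$ is $O(12^N\eps^{-7/10}\Lambda)$, which is at most $\Lambda/\eps$.
\end{proof}

\subsection{Restriction to a Hecke correspondence}
From now on, $q_1\leq\dots\leq q_r$ are pairwise coprime divisors of $q$, and $\iota$ is the map attached to
\[
I=(\mathbb Z/2)^r,\qquad\gamma_J=W_{q_r}^{J_r}\cdots W_{q_1}^{J_1}\quad(J_i\in\{0,1\}).
\]
When $r=0$ it is the identity. For $1\leq s\leq r$ we have $\iota=\iota_s\circ\iota'$. Here $\iota'$ is the map attached to $q_{s+1},\dots,q_r$, and $\iota_s:\X^{2^{r-s}}\to\X^{2^r}$ applies to each coordinate the map attached to $q_1,\dots,q_s$.

\begin{lemma}\label{lem:transfer}
There is a constant $B=B(r)\geq1$, increasing in $r$, with the following property. Suppose that $w$ has complexity at most $R$, where $R\geq2$, and that $q_1\geq R^B$. Then $w\circ\iota_s$ has complexity at most $R\prod_{i\leq s}(2q_i)$, and
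\[
\mu(w\circ\iota_s)\leq\mu(w)+1/R.
\]
\end{lemma}

\begin{proof}
The level is multiplied by $q_1\cdots q_s$ and the Lipschitz constant by at most $2^s$. This gives the first assertion.

Let $M\leq R$ be the level of $w$. Consider first a product of functions $\phi_J:\X\to[0,1]$ of level $M$, indexed by $J\in(\mathbb Z/2)^s$. Its pullback to $\X$ has the form $U(x)V(xW_{q_s})$, where $U$ and $V$ are pullbacks of the same kind for $q_1,\dots,q_{s-1}$. They have level $Mq_1\cdots q_{s-1}$. As $q_s$ is squarefree, its part prime to this level is at least $q_s/R$. By \eqref{eq:mix} and induction, the integral of the pullback is
\[
\prod_J\mu(\phi_J)+O_r\bigl((q_1/R)^{-3/8}\bigr).
\]
So $\mu$ and $(\iota_s)_*\mu$ agree on boxes of level $M$ in $\X^{2^r}$, up to an error of that size.

Put $Y=2^{r+3}R$. Divide the part of $\Gamma(M)\backslash\mathbb H$ with $\hgt\leq Y$ into $R^{O_r(1)}$ cells of diameter at most $1/(RY)$. Replace $w$ by one of its values on each product of cells, and by zero elsewhere. Both measures have uniform marginals, so each integral changes by at most $2^{r+1}/Y$. Hence
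\[
|\mu(w\circ\iota_s)-\mu(w)|\leq\frac1{2R}+R^{O_r(1)}q_1^{-3/8},
\]
and it remains to take $B$ large.
\end{proof}

\subsection{Iteration}

\begin{proposition}\label{prop:iterate}
Let $r\geq0$ and $A\geq2$, and let $j$ be large in terms of $r$, $A$ and $k$. Suppose that $w$ on $\X^{2^r}$ has complexity at most $R_j^A$, that $\mu(w)\leq\eps_j$, and that $q_i\geq R_j^{AB(r)}$ for all $i$. Then $\nu(w)\ll_{r,A}j^{-1/2}$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:step} repeatedly, starting from $w_j=w$. By \eqref{eq:scales} we obtain, for each $i\geq j$, a function $w_i$ of complexity at most $R_i^A$ with $\mu(w_i)\leq\eps_i$. The condition on $\omega(M)$ holds at every step, because $\omega(M)\leq2A\log R_i$.

Let $u$ be a nonzero one-variable function produced at step $i$, of level $M$. Averaging over $K_0(q)$ turns it into a function on $Y_0(D)$, where $D=(q,M)$, and changes neither $\mu(u)$ nor $\nu_f(u)$. We apply Proposition \ref{prop:single} with $Q=R_i^A$ and $L=L_i$. The condition on the primes dividing $q$ holds by Lemma \ref{lem:step}(3). For the other conditions, note that $\ell\geq i^{7/8}$, and that for large $i$
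\[
\eta=\frac1{40AN_ii^{1/8}}\geq i^{-7/24}\geq\ell^{-1/3},\qquad\mu(u)\leq L^{-20N_i}\leq L^{-3C_0}.
\]
So $\nu_f(u)\leq3i^{-7/4}$. Summing \eqref{eq:step}, we find
\begin{equation}\label{eq:sum}
\nu(w)\leq\nu(w_i)+O_r(j^{-1/2})\qquad(i\geq j).
\end{equation}

We now induct on $r$. If $r=0$, then $\nu(w_i)\leq\eps_i\sup F^2$, and we let $i\to\infty$ with $f$ fixed.

Let $r\geq1$ and $B=B(r)$. Take the largest $i\geq j$ with $R_i^{AB}\leq q_1$. Put
\[
R=R_{i-1},\qquad A_s=2A(B+2)^s\quad(s\geq0).
\]
By \eqref{eq:scales}, $R_i^A\leq R^{A_0}$ and $q_1<R^{A_0B}$. Let $s\geq1$ be least such that $s=r$ or $q_{s+1}\geq R^{A_sB}$. Then $q_t<R^{A_{t-1}B}$ for all $t\leq s$. By Lemma \ref{lem:transfer}, the function $w_i\circ\iota_s$ has complexity at most
\[
R^{A_0}\prod_{t\leq s}R^{A_{t-1}B+1}\leq R^{A_s},
\]
and integral at most $\eps_i+R_i^{-A}\leq\eps_{i-1}$. The inductive hypothesis applies to it, with the divisors $q_{s+1},\dots,q_r$, the exponent $A_s$ and the index $i-1$. It gives $\nu(w_i)\ll_{r,A}j^{-1/2}$. Together with \eqref{eq:sum} this completes the induction.
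\end{proof}

Theorem \ref{thm:NH} now lets us remove the restriction on the complexity of the initial function. It is essential for Theorem \ref{thm:main} that the resulting bound does not depend on $r$.

\begin{proposition}\label{prop:limit}
There is a function $\delta(\eps)$, defined for small $\eps>0$ and tending to $0$ with $\eps$, with the following property. Fix $r$ and a Lipschitz function $w:\X^{2^r}\to[0,1]$ of level $M$, such that
\[
\mu(w)\leq\eps,\qquad2^r\leq\eps^{-1/20},\qquad\omega(M)\leq|\log\eps|^{3/2}.
\]
Then $\limsup\nu(w)\leq\delta(\eps)$ along any sequence in which $q,q_1,\dots,q_r\to\infty$.
\end{proposition}

\begin{proof}
Let $j_1$ be the largest index with $\eps\leq\eps_{j_1}$, so that $\eps>\eps_{j_1}^2$. Fix a large $j>j_1$, and apply Lemma \ref{lem:step} at the indices $i=j_1,\dots,j-1$. Its hypotheses hold at the first step. They persist because $(\log\eps_{i+1})^2\geq(\log\eps_i)^2+N_i$.

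The one-variable functions $u$ that arise may depend on $f$, but their levels and Lipschitz constants are bounded in terms of $w$ and $j$. After averaging over $K_0(q)$, they form bounded equicontinuous families on finitely many curves $Y_0(D)$ with $D\mid q$. Weak convergence is uniform on such families. So Theorem \ref{thm:NH} gives $\nu_f(u)=\mu(u)+o(1)$, and step $i$ costs at most $2(0.9)^{N_i}+\eps_i^{2/5}+o(1)$.

By \eqref{eq:scales}, the final function has complexity $O_w(R_j^2)$, which is at most $R_j^3$ when $j$ is large. Proposition \ref{prop:iterate} applies to it once the $q_i$ are large enough. Therefore
\[
\limsup\nu(w)\leq\sum_{i\geq j_1}\bigl(2(0.9)^{N_i}+\eps_i^{2/5}\bigr)+O_r(j^{-1/2}).
\]
Let $j\to\infty$, and define $\delta(\eps)$ to be the sum, which is the tail of a convergent series.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:ac}}\label{sec:proofs}

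Group the primes dividing $q$ according to which of $d_1,\dots,d_m$ they divide. Pass to a subsequence along which the product of each group is constant or tends to infinity. After passing to a further subsequence, we have
\begin{equation}\label{eq:factor}
q=D_0q_1\cdots q_r,\qquad d_a=e_aq_{J_a}\quad(1\leq a\leq m),
\end{equation}
where $q_J=\deg\gamma_J$. Here $q_1\leq\dots\leq q_r$ tend to infinity, while $r$, $D_0$, the divisors $e_a\mid D_0$ and the vectors $J_a\in(\mathbb Z/2)^r$ are fixed. The $J_a$ are distinct, by separation.

Let $\phi$ be a bounded Lipschitz function on $Y_0(1)^m$. For $J\in(\mathbb Z/2)^r$ and a fixed $e$ dividing $q/D_0$, define a function on $\X^{2^r}$ by
\[
\phi_{e,J}(\mathbf x)=\phi\bigl(x_{J+J_1}W_{ee_1},\dots,x_{J+J_m}W_{ee_m}\bigr).
\]
It is Lipschitz, has level $D_0e$, and does not depend on $q$. Its pullback by $\iota$ is the translate by $W_{q_J*e}$ of $z\mapsto\phi(d_1z,\dots,d_mz)$. Since $F$ is $\mathcal W$-invariant,
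\begin{equation}\label{eq:translate}
\nu(\phi_{e,J})=\mu_{f,\mathbf d}(\phi),\qquad\mu(\phi_{e,J})=\mu^{\otimes m}(\phi).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Each marginal of $\mu_{f,\mathbf d}$ tends to $\mu$ by Theorem \ref{thm:NH}, so the sequence is tight. Let $\mu_\infty$ be the limit of a subsequence, along which we may assume \eqref{eq:factor}. Let $\Omega\subset Y_0(1)^m$ be a compact null set. For small $\eps$, choose a Lipschitz function $\phi$ with $1_\Omega\leq\phi\leq1$ and $\mu^{\otimes m}(\phi)\leq\eps$. Proposition \ref{prop:limit}, applied to $\phi_{1,0}$, gives $\mu_\infty(\Omega)\leq\delta(\eps)$. Hence $\mu_\infty(\Omega)=0$, and the theorem follows by inner regularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the theorem fails. Then there are $\kappa>0$ and a real Lipschitz function $\phi$ of mean zero, with $|\phi|\leq1$, such that $\mu_{f,\mathbf d}(\phi)\geq\kappa$ along a subsequence.

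Let $\Phi$ be any average of functions $\phi_{e,J}$. By \eqref{eq:translate}, $\nu(\Phi)\geq\kappa$, and so $\nu\{\Phi\geq\kappa/2\}\geq\kappa/2$. The Lipschitz function $w=\min(1,\max(0,4\Phi/\kappa-1))$ therefore satisfies
\begin{equation}\label{eq:w}
\nu(w)\geq\kappa/2,\qquad\mu(w)\leq\mu\{\Phi\geq\kappa/4\}.
\end{equation}
We shall choose $\Phi$ so that Proposition \ref{prop:limit} applies to $w$ with $\eps$ arbitrarily small. This will contradict \eqref{eq:w}.

By a diagonal argument we may assume that each prime divides either all sufficiently late levels in the sequence or none of them. Let $\mathcal S$ be the set of primes of the first kind.

\emph{Suppose that $\mathcal S$ is infinite.} Fix a factorization \eqref{eq:factor}. Let $P$ be a product of $s$ primes of $\mathcal S$ not dividing $D_0$, and take
\[
\Phi=2^{-s}\sum_{e\mid P}\phi_{e,0}.
\]
By \eqref{eq:one}, applied to $\phi$ as a function of level one on $\X^m$,
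\[
\|\Phi\|^2\ll4^{-s}\sum_{e,e'\mid P}(e*e')^{-3/8}=\prod_{p\mid P}\frac{1+p^{-3/8}}2\leq(0.9)^s.
\]
So $\mu(w)\leq\eps:=C\kappa^{-2}(0.9)^s$ for an absolute constant $C$. Here $r$ is fixed, and the level $D_0P$ of $w$ has $s+\omega(D_0)$ prime factors. Thus Proposition \ref{prop:limit} applies for all large $s$, and $\eps\to0$ as $s\to\infty$.

\emph{Suppose that $\mathcal S$ is finite.} Let $D_0$ be the product of its members. The least prime factor of $q/D_0$ tends to infinity, and so does $\omega(q/D_0)$. By subdividing the groups of primes, we can therefore arrange \eqref{eq:factor} along a subsequence with this $D_0$ and with any prescribed $r\geq2^m$.

Choose greedily a set $\mathcal J\subset(\mathbb Z/2)^r$ of size at least $2^r/m^2$ such that the sets $\{J+J_1,\dots,J+J_m\}$, $J\in\mathcal J$, are pairwise disjoint. Under $\mu$ the functions $\phi_{1,J}$, $J\in\mathcal J$, are independent, have mean zero, and are bounded by $1$. Let $\Phi$ be their average. Hoeffding's inequality gives
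\[
\mu(w)\leq\eps:=\exp\Bigl(-\frac{\kappa^22^r}{32m^2}\Bigr).
\]
The level $D_0$ of $w$ is fixed. Thus Proposition \ref{prop:limit} applies for all large $r$, and $\eps\to0$ as $r\to\infty$.

In both cases we obtain $\kappa/2\leq\delta(\eps)$ for arbitrarily small $\eps$, which is impossible.
\end{proof}

\end{document}
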